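\documentclass[12pt,leqno]{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{pr}[subsection]{Proposition}
\newtheorem{lm}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}

\numberwithin{equation}{subsection}

\def\Z{\mathbf Z}
\def\Q{\mathbf Q}
\def\F{\mathbf F}
\def\cE{\mathcal E}
\def\cO{\mathcal O}
\def\fD{\mathfrak D}
\def\fm{\mathfrak m}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Root numbers in characteristic 2 or 3]
{The root numbers of elliptic curves\\
over a function field\\
of characteristic 2 or 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every global field of characteristic $2$ or $3$, the root numbers of elliptic curves ordered by height are equidistributed, with a power saving. The same method gives an asymptotic formula for the number of curves with prime discriminant.
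\end{abstract}

\maketitle

Let $C$ be a smooth, projective and geometrically connected curve of genus $g$ over a finite field $\F_q$ of characteristic $p$, and let $K$ be its function field. We write $h$ for the order of $\Pic^0(C)$ and $\zeta(s)$ for the zeta function of $C$.

The minimal discriminant $\fD(E)$ of an elliptic curve $E$ over $K$ is an effective divisor on $C$. Its degree is $12d$ for an integer $d\geqslant0$, called the height of $E$. Let $\cE_d$ be the set of isomorphism classes of elliptic curves of height $d$. The root number
$$w(E)=(-1)^{\operatorname{ord}_{s=1}L(E,s)}$$
is the sign in the functional equation of $L(E,s)$. Over any global field, the two signs are expected to occur equally often when the curves are ordered by height. This is the parity part of the conjecture that half of all elliptic curves have analytic rank $0$ and half have analytic rank $1$, cf.\ \cite{KS}. We prove it when $p$ is $2$ or $3$, with no condition on $q$ or on $C$ (Theorems \ref{thmroot} and \ref{thmprime}):

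\smallskip

\noindent{\bf Theorem}. {\it Assume that $p$ is $2$ or $3$. Put $\theta=19/2$ if $p=2$ and $\theta=9$ if $p=3$, and let $\varepsilon>0$.

{\rm 1.} We have
$$\sum_{E\in\cE_d}w(E)=O(q^{(\theta+\varepsilon)d}).$$

{\rm 2.} The number of $E\in\cE_d$ such that $\fD(E)$ is a prime divisor is
$$\frac{q^{10d+1-g}}{6d}+O(q^{(\theta+\varepsilon)d}).$$}

\noindent[The cardinality of $\cE_d$ is asymptotic to a positive constant times $q^{10d}$, see Corollary \ref{corcount}. So assertion 1 says that 50\% of the elliptic curves over $K$ have odd analytic rank.]

\smallskip

The signs remain equidistributed among the semistable curves, and among the curves with squarefree discriminant (Corollary \ref{corfam}). Among the curves with prime discriminant, they are equidistributed if $p=3$, but depend only on the height if $p=2$ (\S\ref{sEx}).

As far as we know, equidistribution in the family of all elliptic curves had not been proved over any global field. The difficulty is that $w(E)$ involves the M\"obius function of the discriminant. This link was studied by Helfgott \cite{H} over $\Q$, and by Conrad, Conrad and Helfgott \cite{CCH} in positive characteristic. Over $\Q$, Bhargava and Shankar \cite{BS} used the twist by $-1$ to obtain equidistribution in a subfamily of density greater than 55\%. Over $\F_q(t)$ with $q$ odd, Feng, Landesman and Rains \cite{FLR} found the distribution of ranks in the limit where $q$ tends to infinity before the height. For fixed $q$, Sawin and Shusterman \cite{SS} proved cancellation of the M\"obius function on the values of a separable polynomial of degree $k$, provided that $p$ is odd and $q>4e^2k^2p^2$. Assertion 2 is the analogue over $K$ of a prediction of Brumer and McGuinness \cite{BM} over $\Q$.

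Our proof rests on the fact that, for $p=2,3$, the discriminant is linear in the coefficient $a_6$ of a Weierstrass equation. When the other coefficients are fixed, it runs through an arithmetic progression, and $w(E)$ is a periodic function times a multiplicative function of it (\S\ref{sdi}). The modulus has exactly half the degree of the discriminant, so the Riemann hypothesis for curves gives no cancellation in a single progression. It does give a mean square bound over all residue classes (\S\ref{sray}). We then let $a_4$ vary, which moves the residue class and keeps the modulus and the multiplicative function fixed (\S\ref{sroot}). For $p\geqslant5$ the discriminant is quadratic in $a_6$, and we obtain nothing in that case.

The implied constants depend only on $C$, on $\varepsilon$, and on the finite set $\Sigma$ when one is present.

\section{Sums over ray classes}\label{sray}

This section collects some consequences of Weil's theorem. The arguments are standard and are valid in any characteristic.

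\subsection{}\label{ssray}
Let $\fm\neq0$ be an effective divisor on $C$, which we also regard as a closed subscheme. We write $v\in\fm$ if the place $v$ lies in its support. Let $\Cl_\fm$ be the ray class group, that is, the group of isomorphism classes of pairs $(M,c)$, where $M$ is a line bundle on $C$ and $c$ is a basis of $M|_\fm$. The class of an effective divisor $D$ prime to $\fm$ is that of $(\cO(D),1)$. Let $\Cl_\fm^n$ be the set of classes of degree $n$. If $\varphi(\fm)$ denotes the order of $H^0(\fm,\cO)^\times$, then
$$\#\Cl_\fm^0=h\,\varphi(\fm)/(q-1).$$

For a unitary character $\eta$ of $\Cl_\fm$, put
$$L(\eta,u)=\prod_{v\notin\fm}(1-\eta(v)u^{\deg v})^{-1}.$$
If $\eta$ is non-trivial on $\Cl^0_\fm$, put $P(u)=L(\eta,u)$. Otherwise $\eta=\beta^{\deg}$ with $|\beta|=1$, and we put $P(u)=(1-\beta u)(1-q\beta u)L(\eta,u)$. By Weil's theorem (cf.\ \cite[Chap.\ 9]{Ro}), $P(u)$ is a polynomial $\prod_i(1-\gamma_iu)$ of degree at most $N=2g+\deg\fm$, and $|\gamma_i|\leqslant q^{1/2}$. Hence the power sums $s_k=\sum_i\gamma_i^k$ satisfy
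\begin{equation}
|s_k|\leqslant Nq^{k/2}.
\label{eqWeil}
\end{equation}

\begin{lm}\label{lmL}
Let $0<\varepsilon<1$.

{\rm 1.} For $|u|\leqslant q^{-1/2-\varepsilon}$, we have $L(\eta,u)^{-1}=O(q^{\varepsilon\deg\fm})$.

{\rm 2.} The number of effective divisors of degree at most $n$ supported on $\fm$ is $O(q^{\varepsilon(n+\deg\fm)})$.
\end{lm}

\begin{proof}
1. The Euler product gives $|s_k|\leqslant\#C(\F_{q^k})+q^k+1=O(q^k)$. Together with (\ref{eqWeil}), this gives $s_k=O(N^{1-\varepsilon}q^{k(1+\varepsilon)/2})$. Therefore
$$\log P(u)^{-1}=\sum_{k\geqslant1}s_ku^k/k=O(N^{1-\varepsilon})$$
on the given disc, and $\exp(O(N^{1-\varepsilon}))=O(q^{\varepsilon\deg\fm})$.

2. The number is at most $q^{\varepsilon n}\prod_{v\in\fm}(1-q^{-\varepsilon\deg v})^{-1}$. The factor at $v$ is at most $q^{\varepsilon\deg v}$ as soon as $q^{\varepsilon\deg v}\geqslant2$, and this excludes only finitely many places of $C$.
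\end{proof}

\begin{pr}\label{prvar}
Let $M$ be a line bundle of degree $n\geqslant0$, and let $c$ run through the bases of $M|_\fm$.

{\rm 1.} Let $\chi$ be a unitary character of $\Cl_\fm$ and let $\Sigma$ be a finite set of places. Let $f$ be a multiplicative function on the effective divisors prime to $\fm$, such that $|f|\leqslant1$ and $f(v)=-\chi(v)$ for every place $v\notin\fm$ outside $\Sigma$. Put
$$B(c)=\sum_{s\in H^0(C,M),\ s|_\fm=c}f(\dv s).$$
Then
$$\sum_c|B(c)|^2=O(q^{n+\varepsilon(n+\deg\fm)}).$$

{\rm 2.} Assume $n\geqslant1$. Let $\pi(c)$ be the number of $s\in H^0(C,M)$ such that $s|_\fm=c$ and $\dv s$ is a prime divisor. Then
$$\sum_c\Bigl|\pi(c)-\frac{(q-1)q^n}{nh\varphi(\fm)}\Bigr|^2=O((\deg\fm)^2q^n).$$
\end{pr}

\begin{proof}
The map $s\mapsto\dv s$ is a bijection from the sections with $s|_\fm=c$ to the effective divisors prime to $\fm$ in the class of $(M,c)$. Two bases define the same class if and only if their ratio lies in $\F_q^\times$. Hence, for any function $\Phi$ on $\Cl^n_\fm$, Parseval's formula for the finite group $\Cl_\fm^0$ gives
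\begin{equation}
\sum_c|\Phi(M,c)|^2\leqslant(q-1)\sum_{\kappa\in\Cl_\fm^n}|\Phi(\kappa)|^2
\leqslant(q-1)\max_\eta\Bigl|\sum_{\kappa\in\Cl_\fm^n}\Phi(\kappa)\eta(\kappa)\Bigr|^2,
\label{eqPar}
\end{equation}
where $\eta$ runs through the unitary characters of $\Cl_\fm$.

1. We may assume $\varepsilon<1$. We have
$$\sum_Df(D)\eta(D)u^{\deg D}=L(\chi\eta,u)^{-1}\prod_{v\notin\fm}G_v(u),$$
where
$$G_v(u)=\frac{1+\sum_{k\geqslant1}f(kv)\eta(v)^ku^{k\deg v}}{1-\chi\eta(v)u^{\deg v}}.$$
Let $|u|\leqslant\rho=q^{-1/2-\varepsilon}$. Since $(1-2^{-1/2})^{-2}<12$, we have $|G_v|\leqslant12$ for every $v$, and $|G_v-1|\leqslant12\rho^{2\deg v}$ for $v\notin\Sigma$. The series $\sum_v\rho^{2\deg v}$ converges. So the product of the $G_v$ is holomorphic and uniformly bounded on this disc. By Lemma \ref{lmL}.1 and Cauchy's inequality,
$$\sum_{\deg D=n}f(D)\eta(D)=O(q^{n/2+\varepsilon(n+\deg\fm)}).$$
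It remains to apply (\ref{eqPar}) and to replace $\varepsilon$ by $\varepsilon/2$.

2. Let $\Phi(\kappa)$ be the number of places $v\notin\fm$ in the class $\kappa$, minus $q^n/(n\,\#\Cl^0_\fm)$. Take the coefficient of $u^n$ in $\log L(\eta,u)$. The places of degree less than $n$ contribute $O(q^{n/2})$. By (\ref{eqWeil}), we get
$$\sum_{v\notin\fm,\ \deg v=n}\eta(v)=O(Nq^{n/2})$$
if $\eta$ is non-trivial on $\Cl^0_\fm$. If $\eta=\beta^{\deg}$, there is an additional term $(q\beta)^n/n$. In both cases $\sum_\kappa\Phi(\kappa)\eta(\kappa)=O(Nq^{n/2})$, and we conclude by (\ref{eqPar}).
\end{proof}

\section{Discriminant in characteristic 2 and 3}\label{sdi}

From now on, $p$ is $2$ or $3$.

\subsection{\it The discriminant as a function of $a_6$}\label{ssdisc}
Consider a Weierstrass equation
\begin{equation}
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6
\label{eqW}
\end{equation}
over a ring of characteristic $p$. Put $b_2=a_1^2+4a_2$ and $b_4=a_1a_3+2a_4$. The usual formulas \cite[III.1]{Si} reduce to $c_4=b_2^2$ and
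\begin{equation}
\Delta=R-b_2^3a_6,
\label{eqlin}
\end{equation}
where
\begin{equation}
R=
\begin{cases}
a_1^4(a_4^2+a_1a_3a_4+a_2a_3^2)+a_1^3a_3^3+a_3^4&\text{ if }p=2,\\
b_4^3+b_2^2b_4^2-b_2^3a_3^2&\text{ if }p=3.
\end{cases}
\label{eqR}
\end{equation}
Let $A$ be the Hasse invariant, equal to $a_1$ if $p=2$ and to $b_2$ if $p=3$. It has weight $p-1$, and $b_2$ is $A^2$ or $A$ respectively.

\begin{lm}\label{lma4}
Let $a_1,a_2,a_3,a_4,a_4'$ be elements of a discrete valuation ring of characteristic $p$, with $A\neq0$. Let $R'$ be obtained from $R$ by replacing $a_4$ by $a_4'$. If $R'\equiv R\pmod{b_2^3}$, then $a_4'\equiv a_4\pmod A$.
\end{lm}

\begin{proof}
Put $\delta=a_4'-a_4$ and suppose that $v(\delta)<v(A)$. If $p=2$, then $R'-R=a_1^4\delta(\delta+a_1a_3)$ has valuation $4v(A)+2v(\delta)<6v(A)$. If $p=3$, then $R'-R=-\delta^3+b_2^2\delta(\delta+b_4)$ has valuation $3v(\delta)<3v(A)$. In both cases, this is less than $v(b_2^3)$.
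\end{proof}

\begin{lm}\label{lmtw}
Let $E$ be an elliptic curve over a field $F$ of characteristic $p$, given by an equation {\rm(\ref{eqW})} with $A\neq0$. Let $\chi\colon\Gal(F_s/F)\to\{\pm1\}$ be the character defined by the equation
\begin{equation}
\begin{cases}
z^2+z=\alpha,\quad\text{where }\alpha=(a_1a_2+a_3)/a_1^3,&\text{ if }p=2,\\
z^2=b_2&\text{ if }p=3.
\end{cases}
\label{eqchi}
\end{equation}
Then $E$ is the quadratic twist by $\chi$ of the curve
$$E_J\colon\ y^2+xy=x^3-J,\qquad J=\Delta/b_2^6=1/j(E).$$
In particular, $a_1,a_2,a_3$ and $\Delta$ determine $E$ up to isomorphism.
\end{lm}

\begin{proof}
If $p=2$, the substitution
$$(x,y)\mapsto\bigl(a_1^2x+a_3/a_1,\ a_1^3y+(a_1^2a_4+a_3^2)/a_1^3\bigr)$$
gives $y^2+xy=x^3+\alpha x^2+J$. Replacing $y$ by $y+zx$ turns this into $E_J$. The two choices of $z$ differ by the automorphism $-1$, which is $(x,y)\mapsto(x,y+x)$.

If $p=3$, we complete the square and translate $x$ to remove the linear term. By (\ref{eqlin}), the result is $y^2=x^3+b_2x^2-b_2^3J$. This is the twist by $b_2$ of $y^2=x^3+x^2-J$, which is isomorphic to $E_J$.
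\end{proof}

\subsection{\it Local invariants}\label{ssloc}
Let $F$ be a local field of characteristic $p$, with valuation $v$. For an elliptic curve $E$ over $F$, let $n_v(E)$ be the valuation of the minimal discriminant, $f_v(E)$ the exponent of the conductor, and $w_v(E)$ the local root number. The last two depend only on the Galois representation $V_\ell E$, for a prime $\ell\neq p$. We have $w_v(E)=1$ if the reduction is good or non-split multiplicative, and $w_v(E)=-1$ if it is split multiplicative \cite{De}, \cite{Roh}. For an elliptic curve over $K$, we have $w(E)=\prod_vw_v(E)$ by \cite[\S9]{De}.

\begin{lm}\label{lmmult}
Let $E$ be an elliptic curve over $F$, given by an integral equation {\rm(\ref{eqW})} with $A\neq0$.

{\rm 1.} The exponent of the conductor of $\chi$ is at most $v(b_2^3)$.

{\rm 2.} If $v(b_2)=0$ and $v(\Delta)>0$, then $n_v(E)=v(\Delta)$, $f_v(E)=1$ and $w_v(E)=-\chi({\rm Frob}_v)$.
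\end{lm}

\begin{proof}
1. If $v(b_2)=0$, then (\ref{eqchi}) is unramified. Suppose that $v(b_2)>0$. If $p=3$, then $\chi$ is tame. If $p=2$, then $\alpha$ has a pole of order at most $3v(a_1)$, so the exponent is at most $3v(a_1)+1\leqslant6v(a_1)$.

2. Since $c_4$ is a unit, the equation is minimal and the reduction is multiplicative. Since $v(J)>0$, the curve $E_J$ has split multiplicative reduction. By Lemma \ref{lmtw}, the reduction of $E$ is split if and only if the unramified character $\chi$ is trivial.
\end{proof}

At the zeros of $b_2$, the ramification may be wild. We shall not need a formula for the local root number there, only a bound for its period.

\begin{pr}\label{prper}
Let $E$ and $E'$ be elliptic curves over $F$, given by integral equations with the same $a_1,a_2,a_3$ and with $A\neq0$. Assume that their discriminants satisfy
$$v(\Delta)=v(\Delta')=n,\qquad v(\Delta'-\Delta)\geqslant v(b_2^3)+n.$$
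Then $n_v$, $f_v$ and $w_v$ take the same values on $E$ and on $E'$.
\end{pr}

\begin{proof}
If $n=0$, both curves have good reduction. Assume $n>0$. Put $\delta=(\Delta'-\Delta)/b_2^3$, so that $v(\delta)\geqslant n$. By (\ref{eqlin}) and Lemma \ref{lmtw}, we may assume that the equation of $E'$ is obtained from that of $E$ by replacing $a_6$ by $a_6-\delta$.

Apply to both equations the same change of variables
\begin{equation}
x=u^2x'+r,\qquad y=u^3y'+u^2sx'+t,
\label{eqch}
\end{equation}
defined over a finite extension of $F$. The resulting equations differ only in their constant terms, by $\delta/u^6$. If one of them is integral, then $12v(u)\leqslant n$, and hence $v(\delta/u^6)\geqslant n/2>0$. In that case both are integral, and they have the same reduction. Applied to changes of variables over $F$, this gives $n_v(E)=n_v(E')$. It now suffices to show that $V_\ell E$ and $V_\ell E'$ are isomorphic.

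Suppose first that $n>6v(b_2)$. With the notation of Lemma \ref{lmtw}, the curves $E_J$ and $E_{J'}$ have split multiplicative reduction. Their representations are non-split extensions of $\Q_\ell$ by $\Q_\ell(1)$, and they are isomorphic because $H^1(F,\Q_\ell(1))$ has dimension $1$. Twisting by $\chi$ gives the assertion.

Suppose next that $n\leqslant6v(b_2)$. Then $j(E)$ is integral, so $E$ acquires good reduction over a finite Galois extension of $F$ \cite{ST}. Let $\psi$ be a change of variables over this extension which carries the equation of $E$ to an integral equation $W$ with unit discriminant. It carries the equation of $E'$ to an integral equation $W'$ with the same reduction $\overline W$. Applying $\psi$ and then reducing identifies both $V_\ell E$ and $V_\ell E'$ with $V_\ell\overline W$.

Let $\sigma\in\Gal(F_s/F)$. The change of variables $\psi\circ\sigma(\psi)^{-1}$ carries $\sigma W$ to $W$, and $\sigma W'$ to $W'$. Since these equations are minimal, it has integral coefficients and its parameter $u$ is a unit \cite[VII.1.3]{Si}. Under either identification, $\sigma$ acts on $V_\ell\overline W$ by its action on the residue field, followed by the reduction of $\psi\circ\sigma(\psi)^{-1}$. So the two representations coincide.
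\end{proof}

\section{Root numbers}\label{sroot}

We put $\theta=(21-p)/2$, as in the introduction.

\subsection{\it Equations over $C$}\label{sseq}
Let $L$ be a line bundle on $C$ of degree $d>\max(0,2g-2)$. Then $\#H^0(C,L^i)=q^{id+1-g}$ for $i\geqslant1$. An {\it equation of type $L$} is a tuple $a=(a_1,a_2,a_3,a_4,a_6)$ with $a_i\in H^0(C,L^i)$. Its discriminant $\Delta(a)$ is a section of $L^{12}$. If $\Delta(a)\neq0$, the equation defines an elliptic curve $E_a$ over $K$, and
$$\dv\Delta(a)=\fD(E_a)+12D_a$$
for an effective divisor $D_a$. For an elliptic curve $E$, let $\omega_E$ be the line bundle on $C$ of invariant differentials of its N\'eron model. Its degree is the height of $E$. The invariant differential of (\ref{eqW}) identifies $L$ with $\omega_{E_a}(D_a)$. Put
$$G_d=(q-1)\prod_{i=1}^3q^{id+1-g}.$$

The next lemma and its corollary are known; see de Jong \cite{dJ} for $K=\F_q(t)$ and Achenjang \cite{Ac} in general. We give the proofs in the form needed below.

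\begin{lm}\label{lmmass}
Let $E$ be an elliptic curve over $K$ and let $D$ be an effective divisor such that $\omega_E(D)\simeq L$. Then the number of equations $a$ of type $L$ with $E_a\simeq E$ and $D_a=D$ is $G_d/\#\Aut E$.
\end{lm}

\begin{proof}
We count these equations together with an isomorphism $E\to E_a$, and must find $G_d$. Such a pair amounts to an isomorphism $L\to\omega_E(D)$, for which there are $q-1$ choices, and a compatible system of Weierstrass coordinates. Locally on $C$, the latter means coordinates $x,y$ on $E$ for which the equation is integral and the invariant differential is the given basis of $L$.

Such coordinates exist locally, by rescaling a minimal equation. Any two choices are related to a minimal equation by changes (\ref{eqch}) with the same $u$ and with integral $r,s,t$ \cite[VII.1.3]{Si}. Hence they differ from each other by a change with $u=1$ and integral $r,s,t$. So the choices form a torsor under a sheaf of groups which is an extension of $L\oplus L^2$ by $L^3$. Since $H^1(C,L^i)=0$ for $i\geqslant1$, this torsor has $\prod_{i=1}^3q^{id+1-g}$ global sections.
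\end{proof}

\subsection{}\label{ssinv}
Let $W$ be a function on the isomorphism classes of elliptic curves over $K$, with $|W|\leqslant1$. Lemma \ref{lmmass} shows that every $\cE_d$ is finite. Put
$$S_d(W)=\sum_{E\in\cE_d}\frac{W(E)}{\#\Aut E},\qquad
T_d(W)=\sum_{D\geqslant0}S_{d-\deg D}(W),$$
where $S_d(W)=0$ for $d<0$. For $d>\max(0,2g-2)$, the lemma gives
\begin{equation}
T_d(W)=\frac1{G_d}\sum_{L\in\Pic^d(C)}\ \sum_{a,\ \Delta(a)\neq0}W(E_a),
\label{eqT}
\end{equation}
where $a$ runs through the equations of type $L$. By M\"obius inversion,
\begin{equation}
S_d(W)=\sum_{D\geqslant0}\mu(D)\,T_{d-\deg D}(W).
\label{eqS}
\end{equation}
There are $O(q^k)$ effective divisors of degree $k$. Hence, for $\beta>1$, a bound $T_d(W)=O(q^{\beta d})$ implies $S_d(W)=O(q^{\beta d})$.

\begin{cor}\label{corcount}
The number of $E\in\cE_d$ with $j(E)=0$ is $O(q^{(11-p)d})$, and
$$\#\cE_d=\frac{2h}{(q-1)\zeta(10)}\,q^{10d+2-2g}+O(q^{(11-p)d}).$$
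\end{cor}

\begin{proof}
The number of equations of type $L$ is $G_d\,q^{10d+2-2g}/(q-1)$. Those with $A=0$ form a proportion $O(q^{-(p-1)d})$ of them. Those with $A\neq0$ and $\Delta=0$ form a proportion $O(q^{-6d})$, by (\ref{eqlin}). The condition $j(E_a)=0$ is equivalent to $A=0$. The order of $\Aut E$ is $2$ if $j(E)\neq0$, and is at most $24$ in any case. So both assertions follow from (\ref{eqT}) and (\ref{eqS}), applied to the characteristic function of $j=0$ and to $W=1$.
\end{proof}

\subsection{\it The residue class of the discriminant}\label{ssnu}
Fix $L$ as in \ref{sseq}, and fix $a_1,a_2,a_3$ with $A\neq0$. Put
$$\fm=\dv(b_2^3),\qquad\deg\fm=6d.$$
The character $\chi$ defined by (\ref{eqchi}) does not depend on the rational basis of $L$ used to write the equation. By Lemma \ref{lmmult}.1 and class field theory, it is a character of $\Cl_\fm$.

For $e\in H^0(\fm,L^{12}|_\fm)$, let $\nu(e)$ be the number of $a_4\in H^0(C,L^4)$ such that $R|_\fm=e$. By (\ref{eqlin}), the number of pairs $(a_4,a_6)$ with a given discriminant $\Delta\in H^0(C,L^{12})$ is $\nu(\Delta|_\fm)$. If $\Delta\neq0$, all these pairs define the same elliptic curve $E_\Delta$, by Lemma \ref{lmtw}.

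By Lemma \ref{lma4}, two values of $a_4$ with the same $R|_\fm$ differ by $A$ times a section of $L^{5-p}$. Therefore
\begin{equation}
\sum_e\nu(e)^2\leqslant\#H^0(C,L^4)\cdot\#H^0(C,L^{5-p})=O(q^{(9-p)d}).
\label{eqnu}
\end{equation}

\begin{thm}\label{thmroot}
Let $\Sigma$ be a finite set of places. For each place $v$, let $\phi_v$ be a function on the pairs of non-negative integers, such that $|\phi_v|\leqslant1$ and $\phi_v(0,0)=1$, and such that $\phi_v(1,1)=1$ if $v\notin\Sigma$. Put $\phi(E)=\prod_v\phi_v(n_v(E),f_v(E))$. Then
$$\sum_{E\in\cE_d}w(E)\phi(E)=O(q^{(\theta+\varepsilon)d}).$$
\end{thm}

Assertion 1 of the Theorem in the introduction is the case $\phi=1$.

\begin{proof}
Put $W=w\phi$. Since $11-p\leqslant\theta$, the curves with $j=0$ and the equations with $A=0$ are negligible, by Corollary \ref{corcount} and its proof. By \ref{ssinv}, it is enough to show that $T_d(W)=O(q^{(\theta+\varepsilon)d})$ for large $d$. There are $h$ choices of $L$, and $G_d/(q-1)$ choices of $(a_1,a_2,a_3)$ for each. By (\ref{eqT}), it thus suffices to prove, with the notation of \ref{ssnu}, that
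\begin{equation}
\sum_{\Delta\neq0}\nu(\Delta|_\fm)W(E_\Delta)=O(q^{(\theta+\varepsilon)d})
\label{eqgoal}
\end{equation}
uniformly in $L,a_1,a_2,a_3$. Here $\Delta$ runs through the non-zero sections of $L^{12}$ with $\nu(\Delta|_\fm)\neq0$.

Write $\dv\Delta=D_0+D$, where $D_0$ is supported on $\fm$ and $D$ is prime to $\fm$. Fix $D_0$, of degree at most $12d$, and let $U(D_0)$ be the corresponding part of the sum (\ref{eqgoal}). Put $M=L^{12}(-D_0)$ and let $\iota\colon M\to L^{12}$ be the inclusion. The sections $\Delta$ with this $D_0$ are the $\iota(s)$, where $s\in H^0(C,M)$ is such that $c=s|_\fm$ is a basis of $M|_\fm$. We have $D=\dv s$ and $\Delta|_\fm=\iota(c)$.

We split $W(E_\Delta)$ into its local factors. By Lemma \ref{lmmult}.2, the product over the places $v\notin\fm$ is $f(\dv s)$, where $f$ is the multiplicative function defined by
$$f(kv)=-\chi(v)\phi_v(k,1)\qquad(k\geqslant1).$$
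It satisfies the hypotheses of Proposition \ref{prvar}.1.

Now let $v\in\fm$. If $s$ and $s'$ have the same restriction $c$, then $\Delta=\iota(s)$ and $\Delta'=\iota(s')$ satisfy
$$v(\Delta)=v(\Delta')=v(D_0),\qquad v(\Delta'-\Delta)\geqslant v(b_2^3)+v(D_0).$$
By Proposition \ref{prper}, the product of the local factors over $v\in\fm$ therefore depends only on $c$. Call it $\tau(c)$, and put $\tau(c)=0$ if $c$ does not occur. With the notation of Proposition \ref{prvar}.1, we obtain
$$U(D_0)=\sum_c\nu(\iota(c))\,\tau(c)\,B(c),\qquad|\tau(c)|\leqslant1.$$

The kernel of $\iota\colon H^0(\fm,M|_\fm)\to H^0(\fm,L^{12}|_\fm)$ has at most $q^{\deg D_0}$ elements. So (\ref{eqnu}) gives
$$\sum_c\nu(\iota(c))^2=O(q^{(9-p)d+\deg D_0}).$$
On the other hand, $M$ has degree $12d-\deg D_0$, and Proposition \ref{prvar}.1 gives
$$\sum_c|B(c)|^2=O(q^{12d-\deg D_0+18\varepsilon d}).$$
The powers of $q^{\deg D_0}$ cancel in the product. By the Cauchy--Schwarz inequality, we get $U(D_0)=O(q^{(\theta+9\varepsilon)d})$. By Lemma \ref{lmL}.2, there are $O(q^{18\varepsilon d})$ divisors $D_0$. Replacing $\varepsilon$ by $\varepsilon/27$, we obtain (\ref{eqgoal}).
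\end{proof}

\begin{cor}\label{corSel}
Let $\ell$ be any prime number. As $d\to\infty$, the proportion of $E\in\cE_d$ whose $\ell^\infty$-Selmer group has odd corank tends to $1/2$.
\end{cor}

\begin{proof}
Trihan and Yasuda \cite{TY} proved, for every $\ell$ including $\ell=p$, that this corank has the same parity as the order of vanishing of $L(E,s)$ at $s=1$. Now apply Theorem \ref{thmroot} and Corollary \ref{corcount}.
\end{proof}

\section{Prime discriminants}\label{sprime}

Let $\mathcal P_d$ be the set of $E\in\cE_d$ such that $\fD(E)$ is a prime divisor.

\begin{thm}\label{thmprime}
For $d\geqslant1$, we have
$$\#\mathcal P_d=\frac{q^{10d+1-g}}{6d}+O(d\,q^{\theta d}).$$
\end{thm}

\begin{proof}
We may assume $d>2g-2$. If $\dv\Delta(a)$ is prime, then $D_a=0$. Also $A\neq0$, since otherwise $\Delta$ would be $a_3^4$ or $b_4^3$. Hence $\Aut E_a$ has order $2$, and Lemma \ref{lmmass} gives
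\begin{equation}
\#\mathcal P_d=\frac2{G_d}\sum_{L\in\Pic^d(C)}\#\{a\mid\dv\Delta(a)\text{ is prime}\}.
\label{eqP}
\end{equation}

Fix $L,a_1,a_2,a_3$ as in \ref{ssnu}. A place of degree $12d$ is prime to $\fm$. So the number of pairs $(a_4,a_6)$ with prime discriminant is $\sum_c\nu(c)\pi(c)$, where $c$ runs through the bases of $L^{12}|_\fm$. By Proposition \ref{prvar}.2, by (\ref{eqnu}) and by the Cauchy--Schwarz inequality,
\begin{equation}
\sum_c\nu(c)\pi(c)=\frac{(q-1)q^{12d}}{12d\,h\,\varphi(\fm)}\sum_c\nu(c)+O(d\,q^{\theta d}).
\label{eqnupi}
\end{equation}

The sum $\sum_c\nu(c)$ counts the $a_4$ such that $R$ and $A$ have no common zero. Modulo $A$, we have $R\equiv a_3^4$ if $p=2$, and $R\equiv(a_1a_3-a_4)^3$ if $p=3$. The sections of $L^3$ if $p=2$, and those of $L^4$ if $p=3$, surject onto the sections over $\dv A$, because $H^1(C,L^2)=0$. The divisor $\fm$ depends only on $a_1$ and $a_2$. It follows that the average of $\sum_c\nu(c)$ over $a_3$ is
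$$q^{4d+1-g}\prod_{v\in\fm}(1-q^{-\deg v})=q^{4d+1-g}\,\varphi(\fm)/q^{6d}.$$
Thus the average of the main term of (\ref{eqnupi}) over $a_3$ is
$$\frac{(q-1)q^{10d+1-g}}{12d\,h}.$$
For each of the $h$ bundles $L$, the number of triples $(a_1,a_2,a_3)$ with $A\neq0$ is $(1+O(q^{-(p-1)d}))\,G_d/(q-1)$. Substituting in (\ref{eqP}) gives the result.
\end{proof}

\begin{cor}\label{corfam}
For each place $v$, let $\Lambda_v$ be a set of pairs of non-negative integers containing $(0,0)$. Assume that $(1,1)\in\Lambda_v$ for all but finitely many $v$. Let $\mathcal F_d$ be the set of $E\in\cE_d$ such that $(n_v(E),f_v(E))\in\Lambda_v$ for every $v$. Then, as $d\to\infty$, the proportion of $E\in\mathcal F_d$ with $w(E)=-1$ tends to $1/2$.
\end{cor}

\noindent[The conditions $f_v\leqslant1$ define the semistable curves. The conditions $n_v\leqslant1$ define the curves with squarefree discriminant.]

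\begin{proof}
For large $d$, the set $\mathcal F_d$ contains $\mathcal P_d$. By Theorem \ref{thmprime}, it has at least a constant times $q^{10d}/d$ elements. Apply Theorem \ref{thmroot}, taking for $\phi_v$ the characteristic function of $\Lambda_v$.
\end{proof}

\section{Examples}\label{sEx}

Let $E$ be a semistable curve of height $d>\max(0,2g-2)$, with $n_v(E)$ odd at each bad place, and let $b$ be the number of bad places. This applies to $E\in\mathcal P_d$, with $b=1$. By Lemma \ref{lmmass}, $E$ has an equation with $D_a=0$. The bad places are not zeros of $c_4=b_2^2$; in particular $A\neq0$. Lemma \ref{lmmult}.2 gives
$$w(E)=(-1)^b\prod_{v\notin\fm}\chi(v)^{v(\Delta)}.$$
We evaluate the product by reciprocity.

\subsection{Characteristic 2}
Write $q=2^r$. Then
\begin{equation}
w(E)=(-1)^{b+rd}.
\label{eqw2}
\end{equation}
To see this, consider the differential form $\alpha\,dJ/J$, with $\alpha$ and $J$ as in Lemma \ref{lmtw}. In any local basis of $L$, it equals $\alpha\,d\Delta/\Delta$, since $b_2^6$ is a square. Let $t_v\in\F_2$ be the trace of its residue at $v$. If $v\notin\fm$, then $\alpha$ is regular at $v$ and $(-1)^{t_v}=\chi(v)^{v(\Delta)}$. If $v\in\fm$, then $\Delta$ and $a_3$ are units at $v$, and (\ref{eqlin}) and (\ref{eqR}) give
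$$\Delta\equiv a_3^4\pmod{a_1},\qquad d\Delta\equiv a_1^2a_3^3\,da_1\pmod{a_1^3}.$$
So $\alpha\,d\Delta/\Delta-da_1/a_1$ is regular at $v$, and $t_v=r\cdot\deg v\cdot v(a_1)$. The sum of these last terms is $rd$, and (\ref{eqw2}) follows from the residue theorem.

In particular, $w$ is constant on $\mathcal P_d$. For instance, {\it every elliptic curve over $\F_4(t)$ with prime discriminant has odd analytic rank}.

\subsection{Characteristic 3}
For a section $s$ of an even power of $L$, let $\bigl(\frac sv\bigr)\in\{0,\pm1\}$ be the quadratic character of its value at $v$, computed with any local basis of $L$. We apply the product formula to the Hilbert symbols $(b_2,\Delta)_v$. At $v\notin\fm$, the symbol is $\chi(v)^{v(\Delta)}$. At $v\in\fm$, the discriminant is a unit congruent to $b_4^3$. Hence
\begin{equation}
w(E)=(-1)^b\prod_{v\in\fm}\Bigl(\frac{b_4}v\Bigr)^{v(b_2)}.
\label{eqw3}
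\end{equation}

In contrast to the previous case, we have
$$\sum_{E\in\mathcal P_d}w(E)=O(d\,q^{9d}).$$
Indeed, the product in (\ref{eqw3}) depends only on $c=\Delta|_\fm$, so it may be inserted as a weight in both sums of (\ref{eqnupi}). The section $b_4$ is uniformly distributed modulo $b_2$ as $a_4$ varies. So the weighted main term vanishes, unless every $v(b_2)$ is even. This exception concerns a proportion $O(q^{-d})$ of the sections $b_2$, and for each of them the main term is $O(q^{10d})$.

\subsection{The curve with a point of order 5}
Let $K=\F_p(t)$ and let $E$ be the curve
$$y^2+(1-t)xy-ty=x^3-tx^2.$$
It has height $1$. The reduction is of type $I_5$ at $0$ and $\infty$, and of type $I_1$ at the zeros of $t^2-11t-1$. This polynomial is irreducible for $p=2,3$, so $b=3$. The conductor has degree $4$; hence $L(E,s)=1$ and $w(E)=1$.

For $p=2$, this agrees with (\ref{eqw2}), as $b+rd=4$. For $p=3$, we have $b_2=t^2+1$ and $b_4=t^2-t$. The norm of $b_4$ modulo $b_2$ is $-1$, which is not a square in $\F_3$, so (\ref{eqw3}) also gives $w(E)=1$.

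\end{document}
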